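\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\ns}{X}
\DeclareMathOperator{\nss}{Y}
\DeclareMathOperator{\ab}{Z}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[The optimal Abramov order]{On the optimal Abramov order of $\mb{F}_p^\omega$-systems of order $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Candela, Gonz\'alez-S\'anchez and Szegedy proved that every ergodic $\mb{F}_p^\omega$-system of order $k$ has an extension that is Abramov of order $k$. We determine, for every $p$ and $k$, the least $D$ such that all these systems are themselves Abramov of order $D$. It equals $k$ exactly when $k\le p+2$, and it grows exponentially in $k$. This gives the complete range of validity of a conjecture of Bergelson, Tao and Ziegler, answering a question of Jamneshan, Shalom and Tao.
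\end{abstract}
\maketitle

\section{Introduction}
The Host--Kra factors \cite{HK} of an ergodic system control its uniformity seminorms, and a system is said to have \emph{order $k$} if it coincides with its $k$-th such factor. For actions of $\Gamma=\mb{F}_p^\omega=\bigoplus_{n\ge1}\mb{F}_p$, one seeks to describe these factors by polynomials. A \emph{polynomial of degree at most $d$} on a $\Gamma$-system $\ns$ is a measurable map $P:\ns\to\mb{T}=\mb{R}/\mb{Z}$ such that $\partial_{h_1}\cdots\partial_{h_{d+1}}P=0$ almost everywhere for all $h_i\in\Gamma$, where $\partial_hP=P\circ T^h-P$. The system is \emph{Abramov of order at most $d$} if the corresponding phases $e^{2\pi iP}$ span a dense subspace of $L^2(\ns)$. Such a system has order $d$, and Bergelson, Tao and Ziegler \cite{BTZ} proposed the converse.

\begin{conjecture}\label{conj}
Every ergodic $\mb{F}_p^\omega$-system of order $k$ is Abramov of order at most $k$.
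\end{conjecture}

\noindent They proved this for $k<p$, and in general they obtained the Abramov property with an unspecified order $C(p,k)$. Candela, Gonz\'alez-S\'anchez and Szegedy \cite{CGSS-p-hom} confirmed the conjecture for $k\le p+1$. Jamneshan, Shalom and Tao \cite{JST2} then disproved it for $p=2$, $k=5$. They asked for the complete range of $(p,k)$ in which it holds, noting that the case $p=2$, $k=4$ was unresolved, as was monotonicity in $k$. The following substitute is valid for all $p$ and $k$.

\begin{theorem}[{\cite[Theorem 1.3]{CGSS}}]\label{thm:source}
Every ergodic $\mb{F}_p^\omega$-system of order $k$ is a factor of an Abramov $\mb{F}_p^\omega$-system of order at most $k$.
\end{theorem}

\noindent This was extended to all groups of bounded exponent in \cite{JST3}, again by passing to an extension of the system. In a related direction, it was shown in \cite{CGSS-JT} that compact finite-rank nilspaces embed in nilmanifolds of the same step, which may be non-abelian.

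In this paper we remove the extension from Theorem \ref{thm:source} and find the exact price of doing so. For $k\le p$ let $D(p,k)=k$. Every $k\ge p+1$ can be written uniquely as
\begin{equation}\label{eq:k}
k=(2j+1)(p-1)+r+r',\qquad j\ge0,\quad 1\le r\le p-1,\quad r'\in\{r,r+1\},
\end{equation}
and we then let
\[
D(p,k)=p^j(pr+r').
\]
For instance $D(2,k)=1,2,3,4,6,8,12,16,24,\ldots$, and for fixed $p$ the order of magnitude of $D(p,k)$ is $p^{k/(2p-2)}$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $p$ be a prime, let $k\ge1$, and let $D=D(p,k)$.
\begin{enumerate}
\item Every ergodic $\mb{F}_p^\omega$-system of order $k$ is Abramov of order at most $D$. Moreover, it has a compact model on which the continuous polynomials of degree at most $D$ separate points.
\item There is an ergodic $\mb{F}_p^\omega$-system of order $k$ that is not Abramov of order at most $D-1$. It can be taken to be the quotient of an Abramov system of order at most $k$ by a finite group of automorphisms.
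\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:range}
Conjecture \ref{conj} holds if and only if $k\le p+2$.
\end{corollary}

\noindent Thus for $k\le p+2$ the extension in Theorem \ref{thm:source} can be taken to be the system itself, and for every $k\ge p+3$ this is impossible in general.

Let us outline the proof. As in \cite{CGSS-p-hom}, part (i) reduces to separating the points of a finite $p$-homogeneous nilspace by polynomials. In Section \ref{sec:coord} we put integer coordinates on such a nilspace and list the relations between them. In Section \ref{sec:upper} we apply a standard-basis argument to these relations. If the terms were ordered by their natural degree, two relations could share a leading term from degree $p+3$ onwards. The main point is to find a modified degree which prevents this and which ends at $D$ instead of $k$. Part (ii) rests on an identity for modules over a finite Heisenberg group, proved in Section \ref{sec:identity}. Section \ref{sec:systems} realizes such modules as groups of polynomials on ergodic systems, and Section \ref{sec:proof} completes the proof.

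Several ingredients have antecedents. Weighted binomial expansions appear in \cite{TZ}, and presentations of nilspaces by translations are developed in \cite{CGSS-free}. Our examples are quotients of shift systems on spaces of polynomials like those of \cite{CGSS}. The use of a generic polynomial map to exploit a finite obstruction is in the spirit of \cite{JST2}, although our obstruction and its verification are different.

Throughout, $\mb{N}$ includes $0$ and $D=D(p,k)$.

\section{Coordinates on finite \texorpdfstring{$p$}{p}-homogeneous nilspaces}\label{sec:coord}
We recall what is needed from nilspace theory \cite[Chapter 3]{Notes1}. A map from $\{0,1\}^d$ to an abelian group has \emph{degree at most $\lambda$} if it has the form $v\mapsto\sum_{|S|\le\lambda}a_S\prod_{i\in S}v_i$. The cubes of a filtered abelian group $(H,H_\bullet)$ are the maps $\sum_Sa_S\prod_{i\in S}v_i$ with $a_S\in H_{|S|}$. A \emph{polynomial of degree at most $\lambda$} on a nilspace is a $\mb{T}$-valued function whose composition with every cube has degree at most $\lambda$.

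A $k$-step nilspace $\ns$ has canonical factors $\pi_\lambda:\ns\to\ns_\lambda$, with $\ns_0$ a point and $\ns_k=\ns$. Each $\ns_\lambda$ is a principal bundle over $\ns_{\lambda-1}$ for an abelian group $\ab_\lambda$. The cubes of $\ns_\lambda$ having the same projection to $\ns_{\lambda-1}$ as a given cube are obtained from it by adding the $\ab_\lambda$-valued maps of degree at most $\lambda$. A fibration $\varphi:H\to\ns$ induces surjective homomorphisms $\zeta_\lambda:H_\lambda\to\ab_\lambda$, vanishing on $H_{\lambda+1}$, such that
\begin{equation}\label{eq:zeta}
\pi_\lambda\varphi(h+h')=\pi_\lambda\varphi(h)+\zeta_\lambda(h')\qquad(h\in H,\ h'\in H_\lambda).
\end{equation}

In this section and the next we fix the following data: a filtered abelian group $H$ with $pH_\lambda\subset H_{\lambda+p-1}$ for all $\lambda\ge1$, a finite $k$-step nilspace $\ns$, a fibration $\varphi:H\to\ns$, and a point $h_0\in H$. Each $\ab_\lambda$ is then a vector space over $\mb{F}_p$. Choose bases of these spaces and list their union as $z_1,\ldots,z_n$, with $z_i\in\ab_{\ell_i}$ and $\ell_1\le\cdots\le\ell_n$. Choose $h_i\in H_{\ell_i}$ with $\zeta_{\ell_i}(h_i)=z_i$, and define
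\[
\psi:\mb{N}^n\to\ns,\qquad \psi(x)=\varphi\Big(h_0+\sum_ix_ih_i\Big).
\]
Let $e_1,\ldots,e_n$ be the standard basis and let $B=\{0,\ldots,p-1\}^n$. For $m\in\mb{N}^n$ we write $|m|=\sum_i\ell_im_i$, $\binom xm=\prod_i\binom{x_i}{m_i}$ and $\partial^m=\prod_i\partial_{e_i}^{m_i}$. A \emph{weighted cube} is a map $\xi:\{0,1\}^d\to\mb{N}^n$ whose $i$-th coordinate has degree at most $\ell_i$ for each $i$. Note that $\binom{\xi}{m}$ then has degree at most $|m|$.

\begin{lemma}\label{lem:box}
The map $\psi$ restricts to a bijection $B\to\ns$. The cubes of $\ns$ are exactly the maps $\psi\circ\xi$ with $\xi$ a weighted cube.
\end{lemma}
\begin{proof}
If $\xi$ is a weighted cube then $h_0+\sum_i\xi_ih_i$ is a cube in $H$, so $\psi\circ\xi$ is a cube. By \eqref{eq:zeta}, the point $\pi_\lambda\psi(x)$ does not depend on the $x_i$ with $\ell_i>\lambda$, and increasing an $x_i$ with $\ell_i=\lambda$ by $1$ adds $z_i$ to it. Hence a point of $\ns$ lifts uniquely to $B$, by choosing the coordinates with $\ell_i=1,2,\ldots,k$ in turn. A cube lifts in the same way: at stage $\lambda$ the required correction is a $\ab_\lambda$-valued map of degree at most $\lambda$, and we expand its coefficients in the basis.
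\end{proof}

The next lemma describes the carries that occur when a coordinate reaches $p$.

\begin{lemma}\label{lem:carry}
Fix $i$ and let $s=\ell_i+p-1$. There is a map $\tau_i(x)=x+\sum_{i':\ell_{i'}\ge s}f_{i'}(x)e_{i'}$ such that $\psi(x+pe_i)=\psi(\tau_i(x))$ for all $x\in\mb{N}^n$, where each $f_{i'}$ is an $\mb{N}$-linear combination of functions $\binom xm$ with $|m|\le\ell_{i'}-s$.
\end{lemma}
\begin{proof}
Since $ph_i\in H_s$, we have $\pi_\lambda\psi(x+pe_i)=\pi_\lambda\psi(x)$ for $\lambda<s$. Let $\lambda\ge s$, and suppose that the $f_{i'}$ with $\ell_{i'}<\lambda$ have been chosen so that the map $\theta(x)=x+\sum_{\ell_{i'}<\lambda}f_{i'}(x)e_{i'}$ satisfies the required identity in $\ns_{\lambda-1}$. Then $\pi_\lambda\psi(x+pe_i)=\pi_\lambda\psi(\theta(x))+\delta(x)$ for some $\delta:\mb{N}^n\to\ab_\lambda$.

Let $\xi$ be a weighted cube. The following maps on $\{0,1\}^d\times\{0,1\}^s$ are cubes of $\ns_\lambda$:
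\[
(v,u)\mapsto\pi_\lambda\psi\big(\xi(v)+u_1\cdots u_s\,pe_i\big),\qquad
(v,u)\mapsto\pi_\lambda\psi\big(\xi(v)+u_1\cdots u_s(\theta(\xi(v))-\xi(v))\big).
\]
For the first this holds because $ph_i\in H_s$, and for the second by the degree bounds on the $f_{i'}$. They agree in $\ns_{\lambda-1}$, so their difference $u_1\cdots u_s\,\delta(\xi(v))$ has degree at most $\lambda$. Hence $\delta\circ\xi$ has degree at most $\lambda-s$.

Given $m$, let each $\xi_{i'}$ be a sum of $m_{i'}$ monomials of degree $\ell_{i'}$, all these monomials being in disjoint sets of variables. Then $d=|m|$ and the top coefficient of $\delta\circ\xi$ is $\partial^m\delta(0)$. This must vanish if $|m|>\lambda-s$, so Newton's formula gives $\delta(x)=\sum_{|m|\le\lambda-s}\binom xm\partial^m\delta(0)$. Expanding the coefficients in the basis of $\ab_\lambda$ yields the $f_{i'}$ with $\ell_{i'}=\lambda$.
\end{proof}

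We identify $\mb{Z}[t]=\mb{Z}[t_1,\ldots,t_n]$ with the free abelian group on $\mb{N}^n$, by letting $x$ correspond to $[x]=\prod_i(1+t_i)^{x_i}=\sum_m\binom xmt^m$. Let $J$ be the kernel of the homomorphism of groups $\mb{Z}[t]\to\mb{Z}[\ns]$ induced by $\psi$. Its elements have no constant term. Call $(i,m)$ \emph{admissible} if $m_{i'}<p$ for all $i'<i$. The map $(i,m)\mapsto m+pe_i$ is a bijection from the admissible pairs onto $\mb{N}^n\setminus B$.

Let $S(m)$ be the multiset obtained by taking $m_i$ copies of $\ell_i$ for each $i$. A \emph{move} on a multiset of positive integers consists in inserting an element, increasing an element, or replacing two elements by their sum. We order $\mb{N}^n$ lexicographically, the first coordinate being the most significant.

\begin{proposition}\label{prop:relations}
The group $J$ is generated by elements
\[
R_{i,m}=t^m\big((1+t_i)^p-1\big)-E_{i,m},\qquad (i,m)\text{ admissible},
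\]
such that every monomial $t^{m'}$ occurring in $E_{i,m}$ has the following properties:
\begin{enumerate}
\item $m'_{i'}\le m_{i'}$ for all $i'\le i$;
\item $S(m')$ is obtained from $S(m)\cup\{\ell_i+p-1\}$ by a sequence of moves.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $R_{i,m}$ be the value at $x=0$ of $\partial^m([x+pe_i]-[\tau_i(x)])$. This lies in $J$, and it has the stated form with $E_{i,m}$ the value at $0$ of $\partial^m([\tau_i(x)]-[x])$. By Vandermonde's identity, the coefficient of $t^{m'}$ in $E_{i,m}$ is the sum of the numbers
\[
\partial^m\Big(\binom{x}{m'-\nu}\prod_{i'}\binom{f_{i'}(x)}{\nu_{i'}}\Big)(0)
\]
over $0\ne\nu\le m'$ supported on the indices $i'$ with $\ell_{i'}\ge s=\ell_i+p-1$. All these indices exceed $i$. Fix $\nu$ for which this number is nonzero. Only points $x\le m$ are involved, so $m'-\nu\le m$, which gives (i).

Moreover, the polynomial in parentheses must contain a monomial divisible by $x^m$. List the indices of $\nu$ with multiplicity as $i_1,\ldots,i_g$. Then
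\[
m\le m'-\nu+u^{(1)}+\cdots+u^{(g)}\qquad\text{for some $u^{(l)}\in\mb{N}^n$ with }|u^{(l)}|\le\ell_{i_l}-s.
\]
So $S(m)$ splits into a sub-multiset of $S(m'-\nu)$ and $g\ge1$ possibly empty blocks, the $l$-th having sum at most $\ell_{i_l}-s$. Put $s$ in the first block, turn the $l$-th block into $\{\ell_{i_l}\}$ by moves, and insert any missing elements. This gives (ii).

By (i), the lexicographically largest monomial of $R_{i,m}$ is $t^{m+pe_i}$, with coefficient $1$. Hence $\mb{Z}[t]$ is generated by the $R_{i,m}$ and the $t^m$ with $m\in B$. The latter generate the same group as the $[x]$ with $x\in B$, and this group meets $J$ trivially by Lemma \ref{lem:box}. So the $R_{i,m}$ generate $J$.
\end{proof}

\section{Separating points by polynomials of degree \texorpdfstring{$D$}{D}}\label{sec:upper}
The aim of this section is the following result.

\begin{proposition}\label{prop:upper}
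The polynomials of degree at most $D$ separate the points of $\ns$.
\end{proposition}

We begin with the modified degree announced in the introduction.

\begin{lemma}\label{lem:w}
There is a function $w:\{0,\ldots,k\}\to\mb{R}$ with $w(0)=0$ such that:
\begin{enumerate}
\item $w(y+1)-w(y)\ge1$ and $w(y)+w(k-y)=D$;
\item $w(a+\delta)-w(a)\le w(b+\delta)-w(b)$ whenever $0\le a\le b$, $\delta\ge0$ and $a+b+\delta\le k$;
\item $w(\ell+p-1)\ge p\,w(\ell)$ whenever $\ell\ge1$ and $2\ell+p-1\le k$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $k\le p$, take $w(y)=y$. Otherwise define $w_0(0)=0$ and $w_0(i(p-1)+y)=p^iy$ for $i\ge0$ and $1\le y\le p$. This function is well defined and convex, and $w_0(y+p-1)=p\,w_0(y)$ for $y\ge1$. With the notation \eqref{eq:k}, put
\[
L=j(p-1)+r,\qquad L'=j(p-1)+r',\qquad T=L+p-1.
\]
Then $L\le L'\le T$, $L'+T=k$ and $w_0(L')+w_0(T)=D$. Let $w(y)=w_0(y)$ on $[0,L']$, let $w(y)=D-w_0(k-y)$ on $[T,k]$, and interpolate linearly on $[L',T]$. Then (i) holds. As $w(T)=w_0(T)$, on $[0,T]$ the function $w$ is convex and at least $w_0$. In (iii) we have $\ell\le L$, so $w(\ell+p-1)\ge w_0(\ell+p-1)=p\,w(\ell)$.

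The increments $\Delta(y)=w(y+1)-w(y)$ satisfy $\Delta(y)=\Delta(k-1-y)$ and are nondecreasing for $y\le(k-1)/2$. Hence $\Delta(y)\le\Delta(y+\delta)$ if $2y+\delta\le k-1$. It follows that $b\mapsto w(b+\delta)-w(b)$ is nondecreasing for $b\le(k-\delta)/2$. This function is also invariant under $b\mapsto k-\delta-b$, which proves (ii).
\end{proof}

Set $w(y)=\infty$ for $y>k$, and write $w(S)=\sum_{a\in S}w(a)$ for a multiset $S$. By (ii) with $a=0$, the function $w$ is superadditive. By (i),
\begin{equation}\label{eq:sum}
w(a)+w(b)\le D\quad\Longrightarrow\quad a+b\le k.
\end{equation}
For $\rho\in\mb{N}$ and a nonempty multiset $S$ of positive integers, define
\begin{equation}\label{eq:wt}
\wt(\rho,S)=\max_{b\in S}\Big(w\big(b+\rho(p-1)\big)+w(S\setminus\{b\})\Big)
\end{equation}
if this is at most $D$, and $\wt(\rho,S)=\infty$ otherwise. We shall use three properties.
\begin{itemize}
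\item[(W1)] Moves do not decrease $\wt$, by superadditivity. Inserting an element or increasing $\rho$ strictly increases a finite value of $\wt$.
\item[(W2)] In computing $\wt$ it suffices to take $b=\max S$. Indeed, if the expression for this $b$ is at most $D$, then \eqref{eq:sum} gives $a+b+\rho(p-1)\le k$ for every other $a\in S$. By Lemma \ref{lem:w}(ii), the expression for $a$ is then no larger.
\item[(W3)] We have $\wt(\rho,S(m))\ge|m|$, since $w(y)\ge y$.
\end{itemize}

The \emph{terms} of a polynomial $\sum_{m\ne0}c_mt^m$ are the pairs $(\ord_pc_m,m)$ with $c_m\ne0$. The \emph{weight} of $(\rho,m)$ is $\wt(\rho,S(m))$. We order the pairs of finite weight by increasing weight, putting the lexicographically larger $m$ first in case of a tie. By (W1) this is a total order. The \emph{leading term} of a polynomial is its first term of finite weight, if it has any.

Suppose that in a finite sum no two summands share a leading term. Then the leading term of the sum is the first of their leading terms, and the sum has none if no summand has one. This follows from (W1) and the ultrametric property of $\ord_p$.

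\begin{lemma}\label{lem:lead}
Let $(i,m)$ be admissible and let $c$ be a nonzero integer with $\ord_pc=\rho$. If $cR_{i,m}$ has a leading term, then either it is $(\rho,m+pe_i)$, or it is $(\rho+1,m+e_i)$ and all elements of $S(m)$ are less than $\ell_i$.
\end{lemma}
\begin{proof}
Write $\ell=\ell_i$ and $S=S(m)$. Let $\alpha$ and $\beta$ be the weights of the terms $(\rho+1,m+e_i)$ and $(\rho,m+pe_i)$, and let $\gamma=\wt(\rho,S\cup\{\ell+p-1\})$. The terms $(\rho+1,m+le_i)$ with $1<l<p$ have infinite weight or weight greater than $\alpha$. By Proposition \ref{prop:relations} and (W1), the terms from $E_{i,m}$ have weight at least $\gamma$, and their exponents are lexicographically smaller than $m+e_i$.

If all elements of $S$ are less than $\ell$, then $\alpha=\gamma$ by (W2), and the conclusion follows.

Otherwise let $b=\max S\ge\ell$, $y=b+\rho(p-1)$ and $S'=S\setminus\{b\}$. It suffices to show that $\beta\le\min(\alpha,\gamma)$. By (W2), $\beta$ equals
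\[
\beta_0=w(y)+p\,w(\ell)+w(S')
\]
whenever $\beta_0\le D$. On the other hand, by \eqref{eq:wt},
\[
\alpha\ge w(y+p-1)+w(\ell)+w(S'),\qquad\gamma\ge w(y)+w(\ell+p-1)+w(S').
\]
We may assume that $\alpha$ or $\gamma$ is finite, and then $\ell+y+p-1\le k$ by \eqref{eq:sum}. As $\ell\le y$, parts (ii) and (iii) of Lemma \ref{lem:w} give
\[
w(y+p-1)-w(y)\ge w(\ell+p-1)-w(\ell)\ge(p-1)w(\ell).
\]
Hence $\beta_0\le\min(\alpha,\gamma)\le D$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
In the first case of Lemma \ref{lem:lead}, the exponent $m+pe_i$ lies outside $B$ and determines $(i,m)$. In the second case, the exponent $m+e_i$ lies in $B$, and $i$ is its last nonzero coordinate, so it again determines $(i,m)$. Thus multiples of distinct generators $R_{i,m}$ never share a leading term. Consequently, no element of $J$ has a leading term of the form $(0,m)$ with $m\in B$.

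Let $K$ be the group generated by the $t^m$ with $|m|>D$. By (W3), the same conclusion holds for $J+K$. Now let $0\ne x\in B$. All terms of $[x]-[0]=\sum_{0\ne m\le x}\binom xmt^m$ have the form $(0,m)$ with $m\in B$. One of them is some $(0,e_i)$, which has weight $w(\ell_i)\le D$. Therefore $[x]-[0]\notin J+K$.

Choose a homomorphism $\chi:\mb{Z}[t]\to\mb{T}$ vanishing on $J+K$ with $\chi([x])\ne\chi([0])$. Since $\chi$ vanishes on $J$, there is $P:\ns\to\mb{T}$ with $P(\psi(y))=\chi([y])$ for all $y\in\mb{N}^n$. Since it vanishes on $K$, we have $P(\psi(y))=\sum_{|m|\le D}\binom ym\chi(t^m)$. By Lemma \ref{lem:box}, $P$ is a polynomial of degree at most $D$ on $\ns$. It separates $\psi(x)$ from $\psi(0)=\varphi(h_0)$. As $h_0$ and $x$ were arbitrary, the result follows.
\end{proof}

\section{An identity for modules over Heisenberg groups}\label{sec:identity}
In this section $k\ge p+1$ is written as in \eqref{eq:k}, and we put
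\[
q=p^j,\qquad N=pq,\qquad N_m=N/p^m\quad(0\le m\le j+1),
\]
so that $D=Nr+qr'$. We have $r+r'\le pr$ except when $(p,r,r')=(2,1,2)$, which we call the \emph{exceptional case}.

Let a group $G$ act on an abelian group $M$ with a chain of subgroups $M=M_0\supset M_1\supset\cdots$, where $M_d=0$ for $d\ge D$. Set $M_d=M$ for $d<0$. We say that $h\in\mb{Z}[G]$ has \emph{height $\ell$} if $hM_d\subset M_{d+\ell}$ for all $d$. Let $a,b,c\in G$, with $c$ central, $ab=cba$ and $c^{N^2}=1$. We make the following assumptions.
\begin{itemize}
\item[(H1)] For every $g\in G$, the element $g-1$ has height $r$.
\item[(H2)] The elements $b-1$ and $a^p-1$ have height $r'$, and $c-1$ has height $r+r'$.
\item[(H3)] In the exceptional case, $c=c_0^2$ for some $c_0\in G$ such that $c_0-1$ has height $2$.
\end{itemize}
By (H1), the augmentation ideal $I$ of $\mb{Z}[G]$ acts nilpotently on $M$.

\begin{proposition}\label{prop:identity}
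If $P\in M$ is fixed by $a^N$ and $b^N$, then it is fixed by $\eta=c^{Nq}$.
\end{proposition}

The proof uses a polynomial with one factor for each cyclic subgroup of order $N$ of $(\mb{Z}/N\mb{Z})^2$, together with some auxiliary polynomials. With $\phi$ denoting Euler's function, these are
\[
\Theta(s,t)=\prod_{i=0}^{N-1}(s-t^i)\prod_{i=0}^{q-1}(t-s^{pi}),\qquad
\Psi_m(s)=(s^N-1)\prod_{i=1}^m(s^{N_i}-1)^{\phi(p^i)}\quad(0\le m\le j).
\]
The roots of $\Psi_m$ are the $N$-th roots of unity, and a root of order $o$ has multiplicity $\min(p^m,N/o)$.

\begin{lemma}\label{lem:theta}
There are $F_0,\ldots,F_j\in\mb{Z}[s,t]$, with $F_0(1,1)\equiv1\pmod p$, such that
\[
\Theta\equiv\sum_{m=0}^j\Psi_m(s)\,F_m(s,t)\,(t^{N_{m+1}}-1)\pmod{t^N-1}.
\]
\end{lemma}
\begin{proof}
Let $0\le m\le j$, let $\zeta^{N_m}=1$, and let $\xi$ be an $N$-th root of unity of order $o$. If $\xi\in\langle\zeta\rangle$, then $\xi=\zeta^i$ for at least $p^m$ values of $i\in[0,N)$. Otherwise $\zeta\in\langle\xi^p\rangle$, and $\zeta=\xi^{pi}$ for $N/o$ values of $i\in[0,q)$. Hence $\Psi_m(s)$ divides $\Theta(s,\zeta)$.

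Let $\Theta_m\in\mb{Z}[s][t]$ be the remainder of $\Theta$ on division by $t^{N_m}-1$. By interpolation at the $N_m$ values of $\zeta$, the monic polynomial $\Psi_m$ divides $\Theta_m$. So $\Theta_m-\Theta_{m+1}=\Psi_mF_m\cdot(t^{N_{m+1}}-1)$ for some $F_m\in\mb{Z}[s,t]$. Since $\Theta_{j+1}=\Theta(s,1)=0$, summing over $m$ gives the congruence.

Now reduce modulo $p$ and put $x=s-1$, $y=t-1$. The lowest homogeneous part of $\Theta$ is $(x^p-xy^{p-1})^qy^q$, in which $x^Ny^q$ has coefficient $1$. The summands with $m\ge1$ are divisible by $x^{N+1}$, the modulus is $y^N$, and the summand with $m=0$ is $x^Ny^qF_0$. Hence $F_0(1,1)\equiv1$.
\end{proof}

From now on $P$ is fixed by $a^N$ and $b^N$. For a power $n>1$ of $p$, the cyclotomic polynomial $\Phi_n$ satisfies
\begin{equation}\label{eq:cyc}
\Phi_n(s)=p\,U_n(s)+(s-1)^{\phi(n)},\qquad U_n\in\mb{Z}[s],\quad U_n(1)=1.
\end{equation}

\begin{lemma}\label{lem:kill}
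For $0\le m\le j$ and $g\in\{a,b\}$ we have $\Psi_m(c)(g^{N_{m+1}}-1)P=0$. If $j\ge1$, then also $(c^{Nq/p}-1)P\in M_{qr}$.
\end{lemma}
\begin{proof}
Let $V=(g^{N_{m+1}}-1)P$ and $\lambda=\phi(N_m)r$. We have $\prod_{i=0}^m\Phi_{N_i}(g)V=(g^N-1)P=0$. Each $U_n(g)$ acts on $M$ with an inverse in $\mb{Z}[g]$, since $g-1$ acts nilpotently. So \eqref{eq:cyc} gives
\[
p^{m+1}V\in\sum_{i=1}^{m+1}(g-1)^{i\phi(N_m)}\,\mb{Z}[g]\,p^{m+1-i}V.
\]
By induction on $n$ it follows that $p^nV\in M_{(n-m)\lambda}$ for all $n\ge0$.

Say that $h\in\mb{Z}[G]$ has \emph{mixed height $\mu$} if it is a sum of elements $p^nh'$ with $h'$ of height $\mu-n\lambda$. Mixed heights add under multiplication, and such an $h$ satisfies
\begin{equation}\label{eq:mixed}
hV\in M_{\mu-m\lambda}.
\end{equation}
Suppose that $g'-1$ has height $\omega$, where $r\le\omega\le pr$. By \eqref{eq:cyc}, $\Phi_n(g')$ has mixed height $\lambda$ for $n\ge N_m$. It has mixed height $\phi(n)\omega$ for $n$ dividing $N_m/p$, because $\phi(n)\omega\le\lambda$ for such $n>1$, and $\Phi_1(g')=g'-1$. Multiplying, we find that
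\begin{equation}\label{eq:power}
(g')^{N_m}-1\ \text{ has mixed height }\ \lambda+\omega N_m/p.
\end{equation}
Outside the exceptional case we take $g'=c$ and $\omega=r+r'$, and see that $c^{N_m}-1$ has mixed height $D/p^m$. In the exceptional case, $c^{N_m}-1=\Phi_{2N_m}(c_0)(c_0^{N_m}-1)$ has mixed height $2\lambda+N_m=2N_m$, which is again $D/p^m$.

The element $\Psi_m(c)$ is a multiple of $(c^{N_m}-1)^{p^m}\prod_{i=0}^{m-1}\Phi_{N_i}(c)$, so it has mixed height $D+m\lambda$. By \eqref{eq:mixed}, $\Psi_m(c)V\in M_D=0$.

For the last claim take $m=1$ and $g=b$. By \eqref{eq:power} with $g'=a$ and $\omega=r$, the element $a^N-1=\Phi_N(a)(a^q-1)$ has mixed height $2\lambda+qr/p=\lambda+qr$. Hence $M_{qr}$ contains $(a^N-1)V=b^{q/p}(c^{Nq/p}-1)P$.
\end{proof}

\begin{lemma}\label{lem:central}
For $1\le m\le j$ and $y\in\mb{N}$ we have $\big(\Psi_m(c^{y+N_{m+1}})-\Psi_m(c^y)\big)P\in I(\eta-1)P$.
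\end{lemma}
\begin{proof}
Put $\tau=c-1$, $\sigma=c^N-1$ and $l=j-m$, so that $N_{m+1}=p^l$. Since $N(r+r')\ge D$, we may compute in the ring $R=\mb{Z}[\tau]/(\tau^N)$, which acts on $M$. By \eqref{eq:cyc}, in $R$ each $\Phi_n(c)$ with $n>N$ is a unit times $p$. Therefore
\begin{equation}\label{eq:sigma}
c^{Np^i}-1\ \text{ is a unit times }\ p^i\sigma\qquad(i\ge0).
\end{equation}
We have $\Psi_m(c^y)=(c^{Ny}-1)\prod_{i=1}^m\beta_i(y)^{p-1}$, where $\beta_i(y)=(c^{yN_i}-1)^{p^{i-1}}$. The first factor lies in $\sigma R$, and it changes by an element of $p^l\sigma R$ when $y$ is replaced by $y+p^l$. Since $N_ip^{i-1}=q$, each $\beta_i(y)$ lies in the ideal $Q=(p\tau,\tau^q)$.

We claim that $\beta_i(y+p^l)-\beta_i(y)\in p^lQ$. For $n$ a power of $p$, let $J_n$ be the ideal generated by the elements $p^s\tau^{n/p^s}$ with $p^s\mid n$. By the binomial theorem, $X\equiv X'\pmod{J_n}$ implies $X^p\equiv(X')^p\pmod{J_{pn}}$. Starting from $c\equiv1\pmod{J_1}$, we get $c^{p^lN_i}\equiv1\pmod{J_{p^lN_i}}$, and then $\beta_i(y+p^l)\equiv\beta_i(y)\pmod{J_{p^lq}}$. The generators of $J_{p^lq}$ with $s<l$ vanish in $R$, and the others lie in $p^lQ$. This proves the claim.

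It follows that $\Psi_m(c^{y+p^l})-\Psi_m(c^y)\in p^l\sigma Q^{m(p-1)}$. Since $Q^{p-1}\subset(p\tau,\tau^{N-q})$ and $\tau^{2(N-q)}=0$, this difference lies in the ideal
\[
\big(p^j\sigma\tau,\ p^{j-1}\sigma\tau^{N-q}\big).
\]
By \eqref{eq:sigma}, the first generator is a unit times $\tau(\eta-1)$. By \eqref{eq:sigma} and Lemma \ref{lem:kill}, the second sends $P$ into $M_{qr+(N-q)(r+r')}$. This group is zero, because $N-q\ge q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:identity}]
Let $\iota:\mb{Z}[s,t]\to\mb{Z}[G]$ be the additive map with $\iota(s^xt^y)=a^xb^y$. Write the factors of $\Theta$ as $(s-1)-(t^i-1)$ and $(t-1)-(s^{pi}-1)$, and expand. This expresses $\iota(\Theta)$ as a signed sum of products, each with $N$ factors of height $r$ and $q$ factors of height $r'$. So $\iota(\Theta)P=0$. The image of any multiple of $t^N-1$ also annihilates $P$. Writing $F_m=\sum_{x,y}F_{m,x,y}s^xt^y$, we deduce from Lemma \ref{lem:theta} that
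\begin{equation}\label{eq:zero}
\sum_{m=0}^j\sum_{x,y}F_{m,x,y}\,a^x\,\Psi_m(a)\,b^y(b^{N_{m+1}}-1)P=0.
\end{equation}

For $y\in\mb{N}$, the element $\Psi_m(c^y)$ is a multiple of $\Psi_m(c)$ in $\mb{Z}[c]$. So by Lemma \ref{lem:kill}, both $a^{N_{m+1}}$ and $b^{N_{m+1}}$ fix $\Psi_m(c^y)P$. Using this for $a$, and $a^NP=P$ to start, an induction on $m$ shows that $\Psi_m(c^ya)P=\Psi_m(c^y)P$. Since $ab^y=b^yc^ya$, this means that $\Psi_m(a)b^yP=b^y\Psi_m(c^y)P$. Using the invariance under $b^{N_{m+1}}$ as well, we obtain
\[
\Psi_m(a)\,b^y(b^{N_{m+1}}-1)P=b^y\big(\Psi_m(c^{y+N_{m+1}})-\Psi_m(c^y)\big)P.
\]
For $m=0$ the right side is $b^yc^{Ny}(\eta-1)P$. For $m\ge1$ it lies in $IW$, where $W=\mb{Z}[G](\eta-1)P$, by Lemma \ref{lem:central}. Hence \eqref{eq:zero} gives $F_0(1,1)(\eta-1)P\in IW$.

Since $\eta^p=1$, we also have $p(\eta-1)P\in IW$. As $F_0(1,1)$ is prime to $p$, we conclude that $W=IW$. But $I$ acts nilpotently, so $W=0$.
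\end{proof}

\section{Abramov systems with a Heisenberg group of automorphisms}\label{sec:systems}
Fix positive integers $e,\ell_1,\ell_2$ with $\ell_1+\ell_2+(e-1)(p-1)=k$, and put $\ell_3=\ell_1+\ell_2$. Let $A=\mb{Z}/p^e\mb{Z}$, and let $G$ be $A^3$ with the product
\[
xx'=(x_1+x_1',\ x_2+x_2',\ x_3+x_3'+x_1x_2').
\]
Write $\epsilon(n)=\max(0,\lceil n/(p-1)\rceil)$, a subadditive function on $\mb{Z}$. For $\ell\ge1$ let $G_\ell$ be the set of $x\in G$ with $x_i\in p^{\epsilon(\ell-\ell_i)}A$ for $i=1,2,3$.

\begin{proposition}\label{prop:system}
There is an ergodic $\Gamma$-system $(\nss,\nu)$, Abramov of order at most $k$, with a right action of $G$ by automorphisms and a $G$-equivariant measurable map $\nss\to G$, such that the following holds. Write $R_gP(y)=P(yg)$. If $P$ is a polynomial of degree at most $d$ on $\nss$ and $g\in G_\ell$, then $R_gP-P$ has degree at most $d-\ell$, and it vanishes if $d<\ell$.
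\end{proposition}

For an $\mb{F}_p$-vector space $V$ and $\ell\ge0$, let $\mc{P}_\ell(V)$ be the compact group of maps $V\to A$ whose $n$-fold differences take values in $p^{\epsilon(n-\ell)}A$, for every $n\ge1$. These groups increase with $\ell$, contain the constants, and are preserved by composition with affine maps between vector spaces. The definition and the Leibniz rule give
\begin{equation}\label{eq:P}
\partial_h\mc{P}_\ell\subset\mc{P}_{\ell-1}\ \ (\ell\ge1),\qquad\mc{P}_\ell\,\mc{P}_{\ell'}\subset\mc{P}_{\ell+\ell'},\qquad p^{\epsilon(\ell-\ell')}\mc{P}_\ell\subset\mc{P}_{\ell'}.
\end{equation}
The map $v\mapsto\bar v$ sending $v\in\mb{F}_p$ to its representative in $\{0,\ldots,p-1\}$ lies in $\mc{P}_1(\mb{F}_p)$. Indeed, $\partial_1\bar v\equiv1\pmod p$, and $\partial_1^p\in p\,\partial_1\mb{Z}[\partial_1]$ as operators on functions on $\mb{F}_p$.

Consider the additive groups of $G$-valued maps
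\[
\mc{G}(V)=\prod_{i=1}^3\mc{P}_{\ell_i}(V),\qquad\mc{G}'(V)=\prod_{i=1}^3\mc{P}_{\ell_i-1}(V).
\]
Restriction to a subspace is surjective on each of them, as one sees by composing with a projection. Let $V_m=\mb{F}_p^m\subset\Gamma$.

\begin{lemma}\label{lem:generic}
There is $f\in\mc{G}(\Gamma)$ with the following property. For all $m,n\ge1$ and all $\theta\in\mc{G}(V_m\times\mb{F}_p^n)$ with $\theta(\cdot,0)=f|_{V_m}$, there is an injective linear map $\iota_\theta:V_m\times\mb{F}_p^n\to\Gamma$ such that $\iota_\theta(x,0)=x$ and $f\circ\iota_\theta=\theta$.
\end{lemma}
\begin{proof}
Run through a list in which each of the countably many triples $(m,n,\theta)$ occurs infinitely often, starting with $f=0$ on $V_0$. Suppose that $f$ has been defined on $V_{m'}$. If $m'\ge m$ and $\theta(\cdot,0)=f|_{V_m}$, extend $f$ to $V_{m'+n}=V_{m'}\times\mb{F}_p^n$ by
\[
f(x,v)=f(x)-f(\pi x)+\theta(\pi x,v),
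\]
where $\pi:V_{m'}\to V_m$ is the projection. Otherwise extend $f$ to $V_{m'+1}$ by composing with the projection onto $V_{m'}$. The resulting map has the required property.
\end{proof}

Let $\nss=f+\mc{G}'(\Gamma)$, let $\nu$ be the Haar measure on this coset, and let $T^hy=y(\cdot+h)$. By \eqref{eq:P}, each $T^h$ is an affine bijection of $\nss$, so it preserves $\nu$. Let $\Omega_n$ be the set of $\omega\in\mc{G}(\Gamma\times\mb{F}_p^n)$ with $\omega(\cdot,0)\in\nss$. This is also a coset of a compact group, and we give it its Haar measure. Each $\omega(\cdot,v)$ lies in $\nss$ by \eqref{eq:P}. Its law is invariant under $\mc{G}'(\Gamma)$, so it equals $\nu$.

\begin{lemma}\label{lem:join}
For each $n\ge1$ there are finitely supported probability measures $\kappa_m$ on $\Gamma^n$ such that, for all $F_v\in L^\infty(\nss)$, $v\in\{0,1\}^n$,
\[
\int_{\Omega_n}\prod_vF_v(\omega(\cdot,v))\,d\omega=\lim_{m\to\infty}\iint\prod_vF_v(T^{v\cdot h}y)\,d\nu(y)\,d\kappa_m(h).
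\]
\end{lemma}
\begin{proof}
Choose $\theta\in\mc{G}(V_m\times\mb{F}_p^n)$ uniformly at random subject to $\theta(\cdot,0)=f|_{V_m}$, and let $\kappa_m$ be the law of $h=(\iota_\theta(0,e_i))_{i\le n}$. For fixed $\theta$ and $\nu$-random $y$, the map $y\circ\iota_\theta$ is uniform on $\theta+\mc{G}'(V_m\times\mb{F}_p^n)$. Averaging over $\theta$, it becomes uniform on
\[
\{\omega\in\mc{G}(V_m\times\mb{F}_p^n):\ \omega(\cdot,0)\in f|_{V_m}+\mc{G}'(V_m)\}.
\]
This is also the law of the restriction of a random $\omega\in\Omega_n$. Since $y(\iota_\theta(x,v))=(T^{v\cdot h}y)(x)$, the two integrals are equal when each $F_v(y)$ depends only on $y|_{V_m}$. All marginals on both sides equal $\nu$, so the general case follows by bounded approximation in $L^1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:system}]
For $u\in\mc{G}'(\Gamma)$, adding $(x,v)\mapsto\bar v\,u(x)$ preserves $\Omega_1$ and its measure. So $\omega(\cdot,0)$ and $\omega(\cdot,1)$ are independent. Lemma \ref{lem:join} then gives $\nu(E)^2=\nu(E)$ for every invariant set $E$, and $\nss$ is ergodic.

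Since $\epsilon(k+1-\ell_i)\ge e$, the functions $y\mapsto y(x)_i/p^e$, for $x\in\Gamma$ and $i=1,2,3$, are continuous polynomials of degree at most $k$. They separate points, so $\nss$ is Abramov of order at most $k$.

Let $G$ act by pointwise right multiplication, that is, $yg=y+g+(0,0,y_1g_2)$. As $y_1g_2\in\mc{P}_{\ell_1}\subset\mc{P}_{\ell_3-1}$, this preserves $\nss$, and it preserves $\nu$ by Fubini's theorem. It commutes with the shifts, and $y\mapsto y(0)$ is $G$-equivariant.

Let $g\in G_\ell$, and suppose first that $P$ has degree at most $\ell-1$. By Lemma \ref{lem:join}, applied to $e^{\pm2\pi iP}$,
\begin{equation}\label{eq:cube}
\sum_{v\in\{0,1\}^\ell}(-1)^{v_1+\cdots+v_\ell}P(\omega(\cdot,v))=0\qquad\text{for almost every }\omega\in\Omega_\ell.
\end{equation}
By \eqref{eq:P}, the map $\gamma(v)=\bar v_1\cdots\bar v_\ell\,(g_1,g_2,g_3)$ lies in $\mc{G}(\mb{F}_p^\ell)$, and $\gamma(0)=0$. Hence pointwise right multiplication by $\gamma$, namely $\omega\mapsto\omega+\gamma+(0,0,\omega_1\gamma_2)$, preserves $\Omega_\ell$ and its measure. On $\{0,1\}^\ell$ it changes only the vertex $(1,\ldots,1)$, which it multiplies by $g$. Comparing \eqref{eq:cube} with its transform gives $R_gP=P$. If $P$ has degree at most $d$ with $d\ge\ell$, we apply this to its $(d-\ell+1)$-fold differences.
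\end{proof}

\section{Proving the main result}\label{sec:proof}
Part (i) of Theorem \ref{thm:main} requires the following known results.

\begin{theorem}\label{thm:known}
Let $k\ge1$.
\begin{enumerate}
\item \textup{\cite[Theorem 1.9]{CGSS-p-hom}} Every ergodic $\Gamma$-system of order $k$ is isomorphic to a compact $p$-homogeneous $k$-step nilspace, with its Haar measure, on which $\Gamma$ acts by translations.
\item \textup{\cite[Theorem 4.2]{CGSS}} Every such nilspace is the image under a fibration of $\mc{H}_{p,k}$. This is a filtered compact abelian group $H$ satisfying $pH_\lambda\subset H_{\lambda+p-1}$ for all $\lambda\ge1$.
\item \textup{\cite[Theorem 2.7.3]{Notes2}} Every compact $k$-step nilspace is an inverse limit, along continuous fibrations, of compact $k$-step nilspaces whose structure groups are Lie groups.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
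Represent the system by a nilspace $\ns$ as in Theorem \ref{thm:known}, and let $\ns'$ be a term of the inverse limit. Composing fibrations gives a fibration $\mc{H}_{p,k}\to\ns'$. The structure groups of $\ns'$ are therefore compact Lie groups annihilated by $p$, so $\ns'$ is finite and Proposition \ref{prop:upper} applies to it.

Pulling back, we find that the continuous polynomials of degree at most $D$ on the nilspace $\ns$ separate its points. Since $\Gamma$ acts by translations, $v\mapsto T^{v\cdot h}x$ is a cube for all $x\in\ns$ and $h\in\Gamma^{D+1}$. So these functions are also polynomials of degree at most $D$ on the system. By the Stone--Weierstrass theorem, their phases span a dense subspace of $C(\ns)$, and hence of $L^2(\ns)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
We use two standard facts: an Abramov system of order at most $k$ has order $k$, and so does every factor of a system of order $k$ (see \cite[Lemma A.35]{BTZ} and \cite[\S1.1]{JST3}).

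For $k=1$, the rotation on $\mb{F}_p$ given by a nonzero homomorphism $\Gamma\to\mb{F}_p$ is an example. For $2\le k\le p$, take the system $\nss$ of Proposition \ref{prop:system} with $(e,\ell_1,\ell_2)=(1,1,k-1)$. The element $(0,0,1)\in G_k$ acts nontrivially and fixes all polynomials of degree less than $k$. So $\nss$ is not Abramov of order at most $k-1$.

Now let $k\ge p+1$, with the notation of Section \ref{sec:identity}. Outside the exceptional case, we apply Proposition \ref{prop:system} with
\[
(e,\ell_1,\ell_2)=(2j+2,r,r'),\qquad a=(1,0,0),\quad b=(0,1,0),\quad c=(0,0,1).
\]
In the exceptional case, where $k=2j+4$, we use instead
\[
(e,\ell_1,\ell_2)=(2j+3,1,1),\qquad a=(1,0,0),\quad b=(0,2,0),\quad c=(0,0,2),
\]
and we set $c_0=(0,0,1)\in G_2$. In both cases $c$ is central, $ab=cba$, $c^{N^2}=1$, $G=G_r$, $b,a^p\in G_{r'}$ and $c\in G_{r+r'}$. For $0\le d<D$ let $M_d$ be the group of polynomials of degree at most $D-1-d$ on $\nss$, modulo null sets. Let $G$ act on $M=M_0$ by $g\mapsto R_g$. Then (H1)--(H3) hold by Proposition \ref{prop:system}.

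Let $\Lambda=\langle a^N,b^N\rangle$. All elements of $\Lambda$ have third coordinate $0$, so $\eta=c^{Nq}=(0,0,p^{e-1})$ is not in $\Lambda$. Let $\ns=\nss/\Lambda$ be the factor given by the $\Lambda$-invariant sets. It is ergodic and has order $k$.

By Proposition \ref{prop:identity}, every polynomial of degree at most $D-1$ on $\ns$, viewed as a function on $\nss$, is fixed by $R_\eta$. However, the set $\{y\in\nss:y(0)\in\Lambda\}$ is $\Lambda$-invariant, has positive measure, and is disjoint from its translate by $\eta$. Its indicator function is therefore not in the closed span of the phases of these polynomials. Thus $\ns$ is not Abramov of order at most $D-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:range}]
By Theorem \ref{thm:main}, the conjecture holds if and only if $D(p,k)\le k$. This is so for $k\le p$. For $k\ge p+1$, the inequality $p^j\ge1+j(p-1)$ gives
\[
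D(p,k)-k\ge(p-1)(r-1)+j(p-1)^2,
\]
with equality when $j=0$. Hence $D(p,k)\le k$ exactly when $j=0$ and $r=1$, that is, when $k\in\{p+1,p+2\}$.
\end{proof}

\section{Final remarks and open questions}
Theorem \ref{thm:main} shows that the Abramov order behaves very badly under factor maps. A quotient by a finite group can raise it from at most $k$ to $D(p,k)$, and no factor map can raise it further.

Jamneshan, Shalom and Tao \cite[\S1]{JST2} formulated a \emph{strong inverse conjecture} for the $U^{k+1}$ norm on $\mb{F}_p^n$, in which the correlating polynomial must be approximable from boundedly many random shifts of the function. They proved that, for each $p$ and $k$, it follows from Conjecture \ref{conj}. Corollary \ref{cor:range} therefore establishes it for $k=p+2$, and in particular for the $U^5$ norm on $\mb{F}_2^n$, a case that they left open. We have not proved that our examples disprove this finitary statement.

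\begin{question}
Does the strong inverse conjecture of \cite{JST2} fail for every prime $p$ and every $k\ge p+3$?
\end{question}

Since Theorem \ref{thm:source} holds for all groups of bounded exponent \cite{JST3}, one can also ask for the price of removing the extension in that generality.

\begin{question}
For $e\ge2$, what is the least $d$ such that every ergodic $(\mb{Z}/p^e\mb{Z})^\omega$-system of order $k$ is Abramov of order at most $d$?
\end{question}

\noindent Pulling back our examples along the quotient map onto $\mb{F}_p^\omega$ shows that the answer is at least $D(p,k)$.

\end{document}
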